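# A refined Hom-form of Grothendieck's anabelian conjecture for solvable fundamental groups of curves over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saïdi and Tamagawa showed that isomorphisms between geometrically pro-$\Sigma$ fundamental groups of hyperbolic curves over finite fields come from geometry when $\Sigma$ is "large". We extend their theorem to open homomorphisms, keep only three solvable steps of the geometric fundamental group, and allow certain sets $\Sigma$ of density zero. For a proper target, the condition on $\Sigma$ concerns a covering of large genus. For isomorphisms between proper curves no covering is needed, and two steps suffice.

§0. Introduction
§1. Review of generalized Jacobians and Fourier transforms
§2. Abundant sets of primes
§3. Frobenius classes in families of characters
§4. Open homomorphisms to geometrically solvable pro-$\Sigma$ fundamental groups
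§5. On morphisms with many values in a subvariety

## §0. Introduction

Let $V$ be a hyperbolic curve of genus $g$ with $r$ geometric cusps over a finite field $k=k_V$, and set $N_V=2g-2+r>0$. Let $\Sigma$ be a set of primes, with complement $\Sigma'$. Write $\Delta_V$ for the maximal pro-$\Sigma$ quotient of $\pi_1^t(\overline V)$. The corresponding quotient of $\pi_1^t(V)$ is an extension
$$1\to\Delta_V\to\Pi_V\to G_k\to1 .$$

**Theorem A** ([Tamagawa], [Mochizuki], [Saïdi-Tamagawa1]). *If $\Sigma$ consists of all primes, or of all primes but the characteristic, every isomorphism $\Pi_U\simeq\Pi_V$ comes from an isomorphism of schemes $U\simeq V$.*

For a torus or an abelian variety $G$ over $k$, the set $\Sigma$ is *$G$-large* if $G_k$ does not act faithfully on $\prod_{l\in\Sigma'}T_lG$.

**Theorem B** ([Saïdi-Tamagawa3], Theorems C and D). *The same conclusion holds if $U$ and $V$ have corresponding coverings whose compactifications have genus at least $2$, and the sets of primes are large for their Jacobians.*

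**Question 0.1.** Does Theorem B extend to open homomorphisms? How much of $\Delta_V$ is needed?

The problem for open homomorphisms is posed in [Saïdi-Tamagawa2], where its birational analogue is treated under hypotheses on decomposition and inertia groups. It is related to étale descent in [Creutz-Voloch]. Finite-step solvable results for isomorphisms of affine curves, using all primes, are in [Yamaguchi]. Closest to our two-step statement is [Booher-Voloch], which recovers a proper curve from all its unramified abelian $L$-functions by means of [Zilber].

Let $k_n/k$ be the extension of degree $n$, and let $\{\Sigma'\}$ denote $\Sigma'$-primary parts.

**Definition 0.2.** The set $\Sigma$ is *$G$-abundant* if there is an infinite set $\mathcal N$ of positive integers such that, for each $e\ge1$, the order of $G(k_{en})\{\Sigma'\}$ is bounded for $n\in\mathcal N$. It is *abundant* if this holds for all tori and abelian varieties over all finite fields.

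Cofinite sets are abundant, and $G$-large sets are $G$-abundant. A large set cannot have density zero ([Saïdi-Tamagawa3], §0), but an abundant set can (Lemma 2.1).

Let $\Delta_V^{[m]}$ be the closed derived series, with $\Delta_V^{[0]}=\Delta_V$ and $\Delta_V^{[\infty]}=1$. Put $\Pi_V^m=\Pi_V/\Delta_V^{[m]}$, and let $\tilde V^m\to V$ be the corresponding covering. Let $U$ be a hyperbolic curve over any finite field, with universal tame covering $\tilde U$. Consider a continuous open homomorphism
$$\alpha:\pi_1^t(U)\to\Pi_V^m,\qquad 2\le m\le\infty .$$
This includes homomorphisms defined on any quotient of $\pi_1^t(U)$.

An open normal subgroup of $\Pi_V^{m-2}$ determines coverings $V'\to V$ and $U'\to U$. Since $\alpha$ respects geometric subgroups (see Lemma 4.2), it induces $\alpha_{V'}:\pi_1^t(\overline{U'})^{\rm ab}\to\Delta_{V'}^{\rm ab}$. A *realization* of $\alpha$ is an $\alpha$-equivariant commutative diagram of schemes
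$$\begin{matrix}\tilde U&\longrightarrow&\tilde V^{m-2}\\ \downarrow&&\downarrow\\ U&\overset f\longrightarrow&V\end{matrix}$$
such that $f$ is dominant and separable, and each resulting morphism $\overline{U'}\to\overline{V'}$ induces $\alpha_{V'}$. For $m=\infty$ this just says that $\alpha$ is induced by $f$.

**Theorem C.** *Let $2\le m\le\infty$ and $d=N_U/N_V$. Suppose that $V$ has a finite covering $V_0$, dominated by $\tilde V^{m-2}$, of genus $g_0$ with $r_0$ cusps, which satisfies one of the following.*

(a) *$r_0\ge3$, the set $\Sigma$ is $\mathbb G_m$-abundant, and either $d\le1$ or $r_0\ge2d+4$.*

(b) *$r_0=0$, the set $\Sigma$ is $J_{V_0}$-abundant, and either $d\le1$, or $V_0$ is not hyperelliptic and $g_0\ge2d+3$.*

*Then every open homomorphism $\pi_1^t(U)\to\Pi_V^m$ has a unique realization.*

Nothing is assumed about characteristics, Frobenius elements or decomposition groups.

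**Theorem D.** (i) *Let $3\le m\le\infty$. Suppose that $\Sigma$ is abundant, or that $V$ is affine and $\Sigma$ is $\mathbb G_m$-abundant. Then, for every $U$, every open homomorphism $\pi_1^t(U)\to\Pi_V^m$ has a unique realization.*

(ii) *Let $2\le m\le\infty$. Suppose that $V$ is proper and $\Sigma$ is $J_V$-abundant, or that $V$ has at least three cusps and $\Sigma$ is $\mathbb G_m$-abundant. Then every isomorphism $\Pi_U^m\simeq\Pi_V^m$ has a unique realization, and $f$ is an isomorphism.*

Theorem C also contains Theorem B, with a hypothesis on $V$ alone.

We outline the proof. It uses neither the characterization of decomposition groups nor cuspidalization.

- Map $V$ to a torus or an abelian variety $G$. By Tate's theorem, $\alpha$ gives an element $\beta\in\operatorname{Hom}(\mathcal J_U,G)\otimes\hat{\mathbb Z}$, where $\mathcal J_U$ is the generalized Jacobian.
- The Frobenius eigenvalues of a character of $V$ occur among those of its pull-back to $U$. We weight the characters so that the eigenvalues on $V$ cluster together. Positivity of the Fejér kernel then forces $\beta$ to send many divisors of bounded degree into a proper subvariety of $G$.
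- Theorem E below shows that $\beta$ is then congruent to a Frobenius twist of one rational homomorphism.
- A second use of the positivity argument produces a correspondence, and from it the morphism $f$.

**Theorem E** (Theorem 5.1). *Let $\pi$ be the Frobenius endomorphism over $k=\mathbb F_q$. Assume that $U(k)\ne\varnothing$, that $\dim\mathcal J_U\ge2$, and that all connected subgroups of the split torus or abelian variety $G$ are defined over $k$. Let $Z\subset G$ be closed. Suppose that, for infinitely many $L$, some $\gamma_L\in\operatorname{Hom}(\mathcal J_U,G)$ sends at least $\delta q^L$ points of $U(k_L)$ into $Z$, where $\delta>0$.*

*Then there are a connected subgroup $H$, an integer $M\ge1$, and $a_1,\dots,a_s\in\operatorname{Hom}(\mathcal J_U,G/H)$ with $s+\dim H\le\dim Z$, such that*
$$M\gamma_L\equiv\pi^{t_{1,L}}a_1+\dots+\pi^{t_{s,L}}a_s\pmod{\pi^L-1}$$
*in $\operatorname{Hom}(\mathcal J_U,G/H)$, for infinitely many $L$ and suitable $t_{i,L}$.*

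The main external inputs are the convolution theory of [Forey-Fresán-Kowalski], which extends [Katz2], and the Mordell–Lang theorem of [Moosa-Scanlon]. The use of a positive kernel goes back to the bounds of Ihara and Drinfeld–Vlăduţ. Lemma 5.2 is a form of Stepanov's method, related to the estimates in [Corvaja-Zannier].

Section 1 collects known results. Section 2 treats abundant sets, and §3 the distribution of Frobenius classes. Theorems C and D are proved in §4. Theorem E is proved in §5, independently of §§3–4.

**Remark 0.3.** (i) One solvable step is not enough. Non-isomorphic curves can have isogenous Jacobians, and an isogeny gives an open homomorphism $\Pi_U^1\to\Pi_V^1$.

(ii) The natural final statement would be Theorem D(i) for every $\Sigma$ containing a prime other than the characteristic. We do not prove this: a finite $\Sigma$ supplies too few characters for our method. Nor do we know whether the bounds on $g_0$ and $r_0$ in Theorem C can be dropped.

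## §1. Review of generalized Jacobians and Fourier transforms

Let $k=\mathbb F_q$ have characteristic $p$. For a semiabelian variety $G$, put $TG=\prod_lT_lG$ and $T_\Sigma G=\prod_{l\in\Sigma}T_lG$. The powers $\pi^t$, for $t\in\hat{\mathbb Z}$, act on these groups. Algebraic subgroups are taken reduced.

We write $\mathcal J_V$ for the generalized Jacobian whose modulus is the reduced boundary of $V$. A base point gives a morphism $V\to\mathcal J_V$, and $\pi_1^t(\overline V)^{\rm ab}=T\mathcal J_V$ ([Serre]). If $\iota:V\to G$ is a morphism and $y\in V^j$, we write $\iota(y)=\sum\iota(y_i)$.

An irreducible variety mapping to $G$ *generates* $G$ if its image lies in no translate of a proper connected subgroup. We use three standard facts.

**(1.a)** If a smooth $W$ generates $G$, the image of $\pi_1(\overline W)$ in $TG$ is open. Indeed, some sum map $W^s\to G$ is dominant.

**(1.b)** If a curve $C$ generates $G$, the closure of a sum of $s$ copies of $\pm C$ has dimension $\min(s,\dim G)$. Indeed, if adding $\pm C$ does not raise the dimension, the sum is stable under $G$. In particular, its stabilizer is finite when $2s\le\dim G$.

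**(1.c)** If $G$ is a torus or an abelian variety, the map $\operatorname{Hom}(\mathcal J_U,G)\otimes\mathbb Z_l\to\operatorname{Hom}_{G_k}(T_l\mathcal J_U,T_lG)$ is surjective for every prime $l$. This follows from [Tate], since $\mathcal J_U$ is isogenous to the product of its toric and abelian parts. For $l=p$, use Tate's theorem for $p$-divisible groups ([Waterhouse-Milne]) and split off the étale part.

**Lemma 1.1.** *Let $W_j\subset\mathcal J_V$ be the closure of the image of $V^j$, and assume $2j\le\dim\mathcal J_V$.*

(i) *No non-zero translation preserves $W_j$.*

(ii) *Let $C\subset\mathcal J_V$ be an irreducible closed curve. If the closure of its $j$-fold sum is a translate of $W_j$, then $C$ is a translate of $W_1$.*

*Proof.* Work over a large algebraically closed field. Call an effective divisor on $V$ generic if its points are algebraically independent over $\bar k$. The map $\operatorname{Sym}^{\dim\mathcal J_V}V\to\mathcal J_V$ is birational. Hence a generic divisor of degree at most $\dim\mathcal J_V$ is the only effective divisor in its class.

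(i) Let $W_j+c=W_j$, and let $D,D'$ be independent generic divisors of degree $j$. Represent $[D]+c$ and $[D']-c$ by generic divisors $D_1,D_1'$. Then $D_1+D_1'=D+D'$. The points of $D_1$ are algebraic over $\bar k(D)$. So $D_1=D$ and $c=0$.

(ii) After translating $C$, the sum has closure $W_j$. For generic $u\in C^j$, let $D(u)$ be the generic divisor of class $\sum u_i$. For an independent $u'$,
$$D(u)+D(u')=D(u_1,u_2',\dots,u_j')+D(u_1',u_2,\dots,u_j).$$
A point of $D(u_1,u_2',\dots,u_j')$ lying in $D(u')$ is algebraic over $\bar k(u_2',\dots,u_j')$, so there are at most $j-1$ such points. Any other point $y_1$ lies in $D(u)$, and is therefore algebraic over $\bar k(u_1)$.

By symmetry, $D(u)=\sum y_i$ with $y_i$ algebraic over $\bar k(u_i)$. Since $\sum(u_i-[y_i])=0$ and the $u_i$ are independent, $u_1-[y_1]$ is constant. ∎

Fix a prime $l\ne p$, taken in $\Sigma$ when $\Sigma$ is given, and identify $\overline{\mathbb Q}_l$ with $\mathbb C$. For functions on $G(k_n)$ put
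$$\hat F(\chi)=\sum_gF(g)\chi(g),\qquad\langle F,F'\rangle=\sum_gF(g)\overline{F'(g)}=\mathbf E\,\hat F\,\overline{\hat F'}.$$
Here $\mathbf E$ is the mean over all characters $\chi$ of $G(k_n)$. Let $\mathcal L_\chi$ be the Lang sheaf of $\chi$. A property holds for *generic* $\chi$ if the proportion of exceptions is $O(q^{-n})$. We write $t_P$ for the trace function of $P$ on $G(k_n)$.

**(1.d)** Let $P$ be a simple perverse sheaf, pure of weight $0$, with support $Z$. The support conditions of [BBD] give $t_P=t^\circ+t'$, where $t^\circ$ is supported on $Z$ and
$$t^\circ=O(q^{-n\dim Z/2}),\qquad\|t'\|\to0 .$$
If $P$ is geometrically simple, then $\|t_P\|\to1$ by [Deligne]. Otherwise $P$ is induced from some $k_e$ with $e>1$, and $t_P=0$ whenever $e\nmid n$.

**Theorem 1.2** ([Forey-Fresán-Kowalski], Chapters 2–4). *Let $G$ be a torus or an abelian variety, and $P$ a semisimple perverse sheaf on $G$, pure of weight $0$.*

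(i) *For generic $\chi$, the cohomology of $P\otimes\mathcal L_\chi$, with or without compact support, lies in degree $0$, and $H^0_c\simeq H^0$. Its dimension $N$ does not depend on $\chi$.*

(ii) *The mean of $\hat t_P$ over any generic set of characters satisfying* (i) *is $t_P(0)+o(1)$.*

(iii) *Modulo objects with $N=0$, the sheaf $P$ generates under convolution a tannakian category with reductive group. Let $K\subset\mathrm U(N)$ be a maximal compact subgroup. Each irreducible representation $\lambda$ of $K$ corresponds to a simple perverse sheaf $P_\lambda$, pure of weight $0$, whose generic cohomology has dimension $\dim\lambda$. The trivial representation corresponds to $\delta_0$, and duality to the Verdier dual pulled back by $-1$. If $\mu\subset\lambda\otimes\lambda'$, then $P_\mu$ is a constituent of the perverse cohomology of $P_\lambda*_!P_{\lambda'}$.*

(iv) *For generic $\chi$, Frobenius on $H^0_c$ defines a conjugacy class $B_\chi$ of $K$ with the same eigenvalues. For each $\lambda$, one has $\operatorname{tr}\lambda(B_\chi)=\hat t_{P_\lambda}(\chi)$ for generic $\chi$.*

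## §2. Abundant sets of primes

Abundance is preserved by finite extension of $k$. If $G\ne0$, a $G$-abundant set is infinite, since each $\#G(k_n)\{l\}$ grows at most polynomially in $n$.

**Lemma 2.1.** (i) *A $G$-large set is $G$-abundant.* (ii) *There are abundant sets of density zero.*

*Proof.* (i) The kernel of the action on $\prod_{l\in\Sigma'}T_lG$ contains $r^c\mathbb Z_r$ for some prime $r$ and some $c$. Hence $G(k_{er^i})\{\Sigma'\}\subset G(k_{er^c})$ for all $i$. Take $\mathcal N=\{r^i\}$.

(ii) Enumerate the pairs $(G,k)$. For a prime $n$, let $S_{i,n}$ be the set of primes $l$ such that $G(k_{en})\{l\}\ne G(k_e)\{l\}$ for some $e\le i$ and one of the first $i$ pairs.

For such an $l$, a power of Frobenius has an orbit of length $n$ on the $l$-power torsion. So either $l=n$, or $l^f\equiv1\pmod n$ for some $f\le f_i$, where $f_i$ depends only on $i$. Thus $S_{i,n}$ has $O_i(n)$ elements, all at least $n^{1/f_i}$, lying in $O_i(1)$ classes modulo $n$.

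For $n=n_i$ large enough, it therefore contains at most a fraction $2^{-i}$ of the primes up to $x$, for every $x$. The union of the finite sets $S_{i,n_i}$ has density zero. It is abundant, with $\mathcal N=\{n_i\}$. ∎

Whenever $L$ runs through an infinite set of positive integers, we fix a non-principal ultrafilter on that set. "Almost all $L$" and limits in $L$ refer to it. For $\mathcal N$ as in Definition 0.2, we transport a single ultrafilter to all the sets $e\mathcal N$.

Let $\Gamma=\operatorname{Hom}(G',G)$, where $G'$ is semiabelian and $G$ is a split torus or an abelian variety. Then $\Gamma_{\mathbb R}$ has a norm with $\|\pi b\|=\varrho\|b\|$, where $\varrho=q$ or $q^{1/2}$ respectively.

**Definition 2.2.** An *expansion* of a sequence $\gamma_L\in\Gamma$ is a finite list of *terms* $(t_i,a_i)$, with positions $t_i=(t_{i,L}\in\mathbb Z/L)_L$ and digits $a_i\in\Gamma_{\mathbb Q}$, such that for some $M\ge1$ clearing denominators
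$$M\gamma_L\equiv\sum_i\pi^{t_{i,L}}Ma_i\pmod{(\pi^L-1)\Gamma}\qquad\text{for almost all }L .$$
Two positions are *near* if they differ by a fixed integer for almost all $L$. We identify $(t+s,a)$ with $(t,\pi^sa)$ for $s\in\mathbb Z$. An expansion is *reduced* if its digits are non-zero and no two positions are near.

Merging near terms and deleting zero digits turns any expansion into a reduced one.

**Lemma 2.3.** *A sequence has at most one reduced expansion.*

*Proof.* It suffices to show that a reduced expansion of $0$ is empty. Otherwise, multiply by a power of $\pi$ to make one position $0$, and represent all positions in $[0,L)$. The gaps between them tend to infinity, as does the gap between the largest and $L$.

So $M\sum\pi^{t_{i,L}}a_i$ is non-zero, because its top term dominates, and it has norm $o(\varrho^L)$. But non-zero elements of $(\pi^L-1)\Gamma$ have norm $\gg\varrho^L$. ∎

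**Lemma 2.4.** *Let $\Sigma$ be $G$-abundant, with $G\ne0$ as above. Let $u\in\hat{\mathbb Z}$. If $\pi^u$ satisfies a non-zero polynomial $\sum c_iX^i\in\mathbb Z[X]$ on $T_\Sigma G$, then $u\in\mathbb Z$.*

*Proof.* For $L\in e\mathcal N$, let $u_L\ge0$ represent $u$ modulo $L$. The endomorphism $\sum c_i\pi^{iu_L}$ kills $G(k_L)\{\Sigma\}$. So a fixed multiple of it kills $G(k_L)$, and is divisible by the separable isogeny $\pi^L-1$.

By Lemma 2.3 there are $i\ne i'$ and $s\in\mathbb Z$ with $(i-i')u\equiv s\pmod L$ for almost all $L\in e\mathcal N$. This congruence also holds for almost all $L\in\mathcal N$, so $s$ depends only on $(i,i')$. One pair $(i,i')$ works for infinitely many factorials $e$. Hence $(i-i')u=s$, and $u\in\mathbb Q\cap\hat{\mathbb Z}=\mathbb Z$. ∎

## §3. Frobenius classes in families of characters

In this section $G$ is a split torus or an abelian variety with $\dim G\ge2$, and $\iota:V\to G$ is a finite morphism which generates $G$. Thus $V$ is proper or has at least three cusps. Put $N=N_V$, so that $N\ge\dim G-1$. Let $Z_j$ be the closure of $\iota(V^j)$.

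Let $\Psi$ be the group of finite-order characters of $\Delta_V$. A property holds for *general* $\psi\in\Psi$ if it holds outside finitely many proper subgroups. The group $\Psi$ is divisible, so it has no proper subgroup of finite index. By B. H. Neumann's lemma, it is not a finite union of proper subgroups.

We say that a character is trivial on a variety if it is geometrically trivial on the smooth locus.

**Lemma 3.1.** *A general $\psi$ has the following properties.*

(i) *The character $\psi\boxtimes\bar\psi$ is non-trivial on every irreducible curve in $\overline V^2$, other than the diagonal, on which $\iota(y_1)-\iota(y_2)$ is constant.*

(ii) *Assume that $\dim G\ge4$ and that $V$ is not a proper hyperelliptic curve. The variety $\iota(y_1)+\iota(y_2)=\iota(y_3)+\iota(y_4)$ has dimension $2$. The character $\psi\boxtimes\psi\boxtimes\bar\psi\boxtimes\bar\psi$ is non-trivial on each of its $2$-dimensional components, except the two on which $\{y_1,y_2\}=\{y_3,y_4\}$.*

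*Proof.* By (1.a), it suffices to show that only finitely many varieties are involved, and that the corresponding maps to $\mathcal J_V$ are non-constant.

(i) The constant lies in the finite stabilizer of $\iota(V)$, so there are finitely many such curves. On each of them $[y_1]-[y_2]$ is non-constant, by Lemma 1.1(i).

(ii) The fibre of $V^2\to G$ over $c$ is infinite only if $\iota(V)=c-\iota(V)$. This happens for finitely many $c$, which gives the dimension.

Our hypotheses make $\operatorname{Sym}^2V\to\mathcal J_V$ injective. If $[y_1+y_2-y_3-y_4]$ is constant on a surface, that constant therefore stabilizes $W_2$. It is zero by Lemma 1.1(i), so $\{y_1,y_2\}=\{y_3,y_4\}$. ∎

Each $\psi$ extends to a finite-order character over some $k_e$. We then say that $\psi$ is *defined over* $k_e$. For the rest of this section, $\psi$ is general and defined over $k$.

Put $\mathcal F_\chi=\psi\otimes\iota^*\mathcal L_\chi$, and apply Theorem 1.2 to $P=\iota_*\psi[1](1/2)$. For generic $\chi$, the class $B_\chi\in\mathrm U(N)$ is the normalized Frobenius on $H^1(\overline V,\mathcal F_\chi)$. Write $t_\lambda$ and $Z_\lambda$ for the trace function and the support of $P_\lambda$.

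For $\sigma\in\mathfrak S_j$ let
$$V_\sigma(n)=\{y\in V(\bar k)^j\mid\pi^ny_i=y_{\sigma(i)}\}.$$
An element $y$ consists of one point of $V(k_{nc})$ for each cycle of length $c$. Let $\psi(y)$ be the product of the traces of $\psi$ at these points, and set
$$\nu_\sigma(g)=q^{-nj/2}\sum_{y\in V_\sigma(n),\ \iota(y)=g}\psi(y).$$
The trace formula gives $\hat\nu_\sigma(\chi)=\pm p_\sigma(B_\chi)$ for generic $\chi$. Here $p_c(B)=\operatorname{tr}B^c$, and $p_\sigma$ is the product of the $p_c$ over the cycles of $\sigma$.

By (1.a), the sheaf $\mathcal F_\chi$ is geometrically trivial for only $O(1)$ characters. At these, $\hat\nu_\sigma=O(q^{nj/2})$. At all others, $|\hat\nu_\sigma|\le N^j$. Hence:

**(3.a)** If $F$ is a product of functions $\hat\nu_\sigma$ and their conjugates, of total degree less than $\dim G$, then the non-generic characters contribute $o(1)$ to $\mathbf E|F|^2$.

**Proposition 3.2.** *Under the hypotheses of Lemma 3.1*(ii), *the following hold as $n\to\infty$.*

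(i) *$K\supset\mathrm{SU}(N)$.*

(ii) *For a dominant weight $\lambda=(\lambda_1\ge\dots\ge\lambda_N)$, put $s_\lambda(\chi)=\operatorname{tr}\lambda(B_\chi)$ for generic $\chi$, and $s_\lambda(\chi)=0$ otherwise. Then $\mathbf E|s_\lambda-\hat t_\lambda|^2\to0$.*

(iii) *Fix $M\ge1$. As $\chi$ runs through the generic characters that are $M$-th powers, the classes $B_\chi$ become equidistributed in $\mathrm{PU}(N)$.*

*Proof.* *Step 1: the fourth moment.* By orthogonality, Lemma 3.1(ii) and Deligne's estimates, $\mathbf E|\hat t_P|^4\to2$. By (3.a), the mean over generic characters has the same limit.

By (1.d), $t_\lambda(0)\to0$ unless $P_\lambda$ is supported at $0$. In that case $\dim\lambda=1$ and $t_\lambda(0)=\omega^n$ with $|\omega|=1$, where $\omega=1$ only for the trivial representation. Apply Theorem 1.2(ii) and take Cesàro means in $n$. We obtain $\int_K|\operatorname{tr}|^4=2$.

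So the representation $\mathrm{Ad}$ on trace-zero matrices is irreducible. Larsen's alternative ([Katz1], Theorem 1.1.6) says that a compact subgroup of $\mathrm U(N)$ with fourth moment $2$ either contains $\mathrm{SU}(N)$ or is finite modulo scalars.

*Step 2: the finite case does not occur.* Suppose it does. Put $F(\chi)=|\hat t_P(\chi)|^2-1$ for generic $\chi$, and $F=0$ elsewhere. Then $F$ takes values in a fixed finite set of algebraic integers, and $\mathbf E|F|^2\to1$.

Choose a finite set $S\ni p$ of primes such that these values remain distinct modulo every prime not above $S$. For large primes $n$, the group $H=G(k_n)\{S\}$ equals $G(k)\{S\}$.

Let $\chi,\chi'$ be generic, with quotient of $l'$-power order for some $l'\notin S$. Their character sums are congruent modulo the primes above $l'$, so $F(\chi)=F(\chi')$.

Now take a random pair $\chi,\chi'$ with the same restriction to $H$. Pass from $\chi$ to $\chi'$ by changing one primary component at a time. There are $O(n)$ intermediate characters, each uniformly distributed. So $F(\chi)=F(\chi')$ with probability $1-O(nq^{-n})$. It follows that
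$$\mathbf E|F|^2=\sum_{h\in H}\bigl|\mathbf E\,F(\chi)\bar\chi(h)\bigr|^2+o(1)=\sum_{h\in H}|t_{\rm Ad}(h)|^2+o(1).$$
The second equality is Theorem 1.2(ii) for translates of $P_{\rm Ad}$. As $\dim\mathrm{Ad}>1$, this sheaf is not supported at a rational point. So the right side tends to $0$, a contradiction. This proves (i).

*Step 3.* If $\mu\ne0$ and $\sum\mu_i=0$, then $\dim\mu>1$, so $\mathbf Es_\mu\to0$. Hence $\mathbf E|s_\lambda|^2\to1$ for every $\lambda$. In particular $t_\lambda\ne0$ for all large $n$. By (1.d), $P_\lambda$ is geometrically simple and $\|t_\lambda\|\to1$. Since $s_\lambda=\hat t_\lambda$ generically, (ii) follows.

For $\mu$ as above we now have $\dim Z_\mu>0$, so $\sup|t_\mu|\to0$. The mean of $s_\mu$ over $M$-th powers is $\sum_{h\in G(k_n)[M]}t_\mu(h)+o(1)$, which tends to $0$. This is (iii). ∎

**Proposition 3.3.** *Assume in addition that $j\ge1$ and $2j+2<\dim G$. If $\sum\lambda_i=j$, then $\dim Z_\lambda\ge j$. The inequality is strict unless $\lambda$ is a partition of $j$.*

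*Proof.* Let $s\le j+1$. Then $2s<\dim G$ and $2s\le N$. Say that $\mu$ has *size* $s$ if its positive entries sum to $s$ and its negative entries sum to $-s$.

*Step 1. Claim: if $\mu$ has size $s$, then $\dim Z_\mu=2s$.*

Write $|\operatorname{tr}|^{2s}=\sum m_\mu\operatorname{tr}\mu$. A weight of size $s$ is a pair of partitions of $s$, and its multiplicity is the product of the dimensions of the corresponding representations of $\mathfrak S_s$ ([Stembridge]). So the sum of $m_\mu^2$ over the weights of size $s$ is $(s!)^2$. All other $\mu$ occur in $|\operatorname{tr}|^{2s-2}$, and have $\dim Z_\mu\le2s-2$.

Let $\hat\kappa=|\hat t_P|^{2s}$. All the $Z_\mu$ lie in the closure of $Z_s-Z_s$, which has dimension $2s$. Choose a dense open subset $Z^\circ$ of this closure that misses the $Z_\mu$ of smaller dimension, and over which $V^{2s}$ has finite fibres. By (3.a), Proposition 3.2 and (1.d),
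$$\sum_{g\in Z^\circ(k_n)}|\kappa(g)|^2\longrightarrow\sum_{\dim Z_\mu=2s}m_\mu^2 .$$
The left side is $q^{-2sn}$ times a character sum over $V^{2s}\times_{Z^\circ}V^{2s}$. This variety has dimension $2s$. It has $(s!)^2$ components, the graphs of permutations, on which the summand is $1$.

Taking Cesàro means in the trace formula shows that the limit is at least $(s!)^2$. Hence every $\mu$ of size $s$ contributes to it.

*Step 2.* Put $h=\lfloor N/2\rfloor$ and
$$w=\sum_{i\le h}(\lambda_i-\lambda_{N+1-i})=\sum_i|\lambda_i-c|,$$
where $c$ is an integral median of the $\lambda_i$. If $c\ne0$, then $w\ge N-j>j$. If $c=0$, then $w\ge j$, with equality only for partitions. It remains to show that $w\ge s$ implies $\dim Z_\lambda\ge s$.

Let $\mathfrak n$ be the abelian nilradical of the parabolic of type $(h,N-h)$. It raises the corresponding grading of $\lambda$ by one. The top and bottom degrees differ by $w$, and the bottom piece generates $\lambda$ under $\mathfrak n$. So $\operatorname{Sym}^s\mathfrak n\to\operatorname{End}(\lambda)$ is non-zero.

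Its image commutes with $\mathfrak n$. A highest weight vector for the Levi subgroup in this image is therefore one for $\mathrm{GL}_N$, and its weight $\mu$ has size $s$. Thus $\mu\subset\lambda\otimes\lambda^\vee$, and $Z_\mu$ lies in the closure of $Z_\lambda-Z_\lambda$. Step 1 gives $2s\le2\dim Z_\lambda$. ∎

## §4. Open homomorphisms to geometrically solvable pro-$\Sigma$ fundamental groups

Both main theorems follow from a statement about metabelian quotients.

**Theorem 4.1.** *Let $\iota:V\to G$ be as in §3, possibly after a finite extension of $k_V$, and let $\Sigma$ be $G$-abundant. Put $d=N_U/N_V$. Assume either*

(I) *$d\le1$, or*

(II) *$\dim G\ge2d+3$ and $V$ is not a proper hyperelliptic curve.*

*Let $\alpha:\pi_1^t(U)\to\Pi_V^2$ be open. Then exactly one separable dominant morphism of schemes $\overline U\to\overline V$ induces the same map $\alpha_*:T\mathcal J_U\to T_\Sigma\mathcal J_V$ as $\alpha$.*

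The statement is unaffected by finite extensions of the constant fields. In case (II) we may assume $d>1$.

**Lemma 4.2.** *After such extensions, $k_U=k_V=k$ and $\alpha$ is a homomorphism over $G_k$. Moreover, $\alpha(\pi_1^t(\overline U))$ is open in the geometric subgroup of $\Pi_V^2$.*

*Proof.* The Frobenius coinvariants of $T\mathcal J_U$ are finite. So $\alpha$ respects geometric subgroups, and induces an open map $\hat{\mathbb Z}\to\hat{\mathbb Z}$. This map is multiplication by some $u$, and is injective. This gives the second assertion.

The characteristic polynomial of Frobenius of $\mathcal J_U$ now annihilates $\pi^u$ on $T_\Sigma G$. By Lemma 2.4, $u\in\mathbb Z$. All Frobenius eigenvalues have absolute value greater than $1$, so $u>0$. Extending $k_V$, we may take $u=1$.

For each geometrically abelian $\Sigma$-covering $V'$, the Frobenius eigenvalues of $V'$ then occur among those of the corresponding $U'$. We compare the cardinalities $q_U$ and $q_V$ of the constant fields.

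If $V$ is affine, choose $V'$ of positive genus. It has both weights, so $\{q_V^{1/2},q_V\}\subset\{q_U^{1/2},q_U\}$ and $q_U=q_V$.

If $V$ is proper and $q_U\ne q_V$, all eigenvalues of every $V'$ come from the toric part of $\mathcal J_{U'}$. Then every $V'$ is supersingular. But $\Sigma$ is infinite, and $\overline V$ has cyclic étale coverings of every large prime degree whose new part is ordinary ([Raynaud], §4.3). This is a contradiction. ∎

**Lemma 4.3.** *The morphism in Theorem 4.1 is unique.*

*Proof.* Let $f,f'$ be two such morphisms. The absolute Frobenius acts trivially on fundamental groups. After composing $f'$ with a power of it, we may write $f'=\tau f''$. Here $\tau\in G_k$, and $f$ and $f''$ induce the same isomorphism of constant fields.

Both $f$ and $f''$ induce surjections of generalized Jacobians. Since $f_*=\tau f''_*$, their kernels have the same identity component. So a non-zero multiple of $\tau$ acts on $T_\Sigma\mathcal J_V$ as an endomorphism of $\mathcal J_V$. By Lemma 2.4, $\tau$ is an integral power of Frobenius.

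After composition with powers of the absolute Frobenius, $f$ and $f'$ therefore agree on constants and induce the same homomorphism of Jacobians. They differ by a translation preserving $V$, so they agree by Lemma 1.1(i). Separability now gives $f=f'$. ∎

Extend $k$ so that $U$ has a rational base point $x_0$, all connected subgroups of $G$ are defined over $k$, and some general $\psi_0$ is defined over $k$. By weights, $\dim\mathcal J_U\ge\dim G\ge2$.

Put $\Gamma=\operatorname{Hom}(\mathcal J_U,G)$, whose elements we view as morphisms $U\to G$. By (1.c), there is $\beta\in\Gamma\otimes\hat{\mathbb Z}$ which induces $\iota_*\alpha_*$ at the primes of $\Sigma$ and is zero at the other primes. Choose $\beta_L\in\Gamma$ with $\beta_L\equiv\beta\pmod{\pi^L-1}$.

Let $\mathcal N$ be as in Definition 0.2. Call $M\ge1$ *adapted to $e$* if it kills $G(k)$ and all the groups $G(k_L)\{\Sigma'\}$ for $L\in e\mathcal N$. For such $L$, and for every character $\chi$ of $G(k_L)$ that is an $M$-th power,
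$$\alpha^*\iota^*\mathcal L_\chi\simeq\beta_L^*\mathcal L_\chi\quad\text{on }U_{k_L}.\tag{4.1}$$

To see this, note that the two sides agree geometrically by construction. The Frobenius of $x_0$ maps under $\iota_*\alpha$ to an element $(g,\mathrm{Frob})$ of $G(k_L)\{\Sigma\}\rtimes G_k$. Its $L$-th power has first component $\sum_{i<L}\pi^ig\in G(k)$, which $\chi$ kills. So both sides are trivial at $x_0$.

Write $\operatorname{Tr}=1+\pi^L+\dots+\pi^{(j-1)L}$. The next result is the central estimate.

**Proposition 4.4.** *Let $\psi$ be general and defined over $k_e$, let $\psi'=\alpha^*\psi$, and let $M$ be adapted to $e$. There are $j\ge1$ with $2j\le\dim G$, a permutation $\sigma\in\mathfrak S_j$, and $c>0$ with the following property. For every dense open $Z^\circ\subset Z_j$ and almost all $L\in e\mathcal N$,*
$$\Bigl|\sum\psi'(x)\overline{\psi(y)}\Bigr|\ge c\,q^{jL}.$$
*The sum is over those $x\in U(k_{jL})$ and $y\in V_\sigma(L)$ for which $\iota(y)\in Z^\circ$ and $M\operatorname{Tr}\beta_L(x)=M\iota(y)$.*

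*Proof.* Put $Q=q^L$ and $N=N_V$. Let $\mathbf E'$ denote the mean over generic characters of $G(k_L)$ that are $M$-th powers.

*Step 1: inclusion of eigenvalues.* The group $H^1(\overline V,\mathcal F_\chi)$ is computed by $\Delta_V/\Delta_V^{[2]}$. By Lemma 4.2, it injects Frobenius-equivariantly into $H^1(\overline U,\alpha^*\mathcal F_\chi)$.

Apart from $O(1)$ characters, $\alpha^*\mathcal F_\chi$ is geometrically non-trivial, and this second group has dimension $N_U$. Let $A_\chi$ be the multiset of normalized eigenvalues on its part of weight one. For generic $\chi$,
$$B_\chi\subset A_\chi,\qquad\#A_\chi\le dN .$$

For $1\le j<\dim G$, define
$$\mu_j(g)=-Q^{-j/2}\sum_{x\in U(k_{jL}),\ M\operatorname{Tr}\beta_L(x)=Mg}\psi'(x).$$
Its Fourier transform vanishes outside the $M$-th powers. On them, with $O(1)$ exceptions, (4.1) and the trace formula give
$$\hat\mu_j(\chi)=\#G(k_L)[M]\cdot p_j(A_\chi)+o(1).$$
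At the exceptions it is $O(Q^{j/2})$. Hence $\|\mu_j\|=O(1)$. Also $\sum_g|\mu_j(g)|=O(Q^{j/2})$.

*Step 2: case* (I). Here $A_\chi=B_\chi$. Take $j=1$. By Lemma 3.1(i),
$$-\langle\mu_1,\nu_\sigma\rangle=Q^{-1}\sum_{M\iota(y_1)=M\iota(y_2)}\psi(y_1)\overline{\psi(y_2)}+o(1)\longrightarrow1 .$$
The complement of $Z^\circ$ is finite, so the restriction of $\nu_\sigma$ to it has norm $o(1)$. Removing it gives the assertion.

*Step 3: case* (II). Let $J=\lfloor d\rfloor$ and $w_j=1-|j|/(J+1)$. The Fejér kernel $\Phi(z)=\sum_{|j|\le J}w_jz^j$ is non-negative on the unit circle. Summing $\Phi(a\bar b)$ over $a\in A_\chi$ and $b\in B_\chi$ gives
$$dN^2+2\operatorname{Re}\sum_{j=1}^Jw_j\,p_j(A_\chi)\overline{p_j(B_\chi)}\ \ge\ R(B_\chi):=\sum_{b,b'\in B_\chi}\Phi(b'\bar b).$$
The function $R$ is continuous on $\mathrm{PU}(N)$, and its value at the identity is $(J+1)N^2>dN^2$. So for $\phi=|\operatorname{tr}|^{2i}$, with $i$ fixed and large, $\int\phi\cdot(R-dN^2)>0$.

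Multiply the inequality by $\phi(B_\chi)$ and apply Proposition 3.2(iii). For some $j\le J$, the mean
$$\mathbf E'\,p_j(A_\chi)\overline{(\phi p_j)(B_\chi)}$$
has a non-zero limit. Expand $\phi p_j$ in irreducible characters and use Proposition 3.2(ii). We find $\lambda$ with $\sum\lambda_i=j$ and $\lim\langle\mu_j,t_\lambda\rangle\ne0$.

On the other hand, Step 1 and (1.d) give
$$\langle\mu_j,t_\lambda\rangle=O(Q^{(j-\dim Z_\lambda)/2})+o(1).$$
By Proposition 3.3, $\lambda$ must be a partition of $j$.

The characters indexed by partitions of $j$ span the same space as the $p_\sigma$. So $\lim\langle\mu_j,\nu_\sigma\rangle\ne0$ for some $\sigma$. Moreover, up to an error of norm $o(1)$, the function $\nu_\sigma$ is a fixed combination of functions $t_\lambda$ with $\dim Z_\lambda\ge j$. Its restriction to $Z_j\setminus Z^\circ$ therefore has norm $o(1)$, and may be removed. ∎

**Proposition 4.5.** *There is a non-zero $a\in\Gamma_{\mathbb Q}$ such that, for each $e$, the sequence $(\beta_L)_{L\in e\mathcal N}$ has a one-term expansion $(t^{(e)},a)$. There is $t\in\hat{\mathbb Z}$ such that, for each $e$, one has $t^{(e)}_L\equiv t\pmod e$ for almost all $L\in e\mathcal N$.*

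*Proof.* Apply Proposition 4.4 to $\psi_0$, choosing $Z^\circ$ so that $V^j$ has finite fibres over it. Then $\operatorname{Tr}\beta_L$ sends $\gg q^{jL}$ points of $U(k_{jL})$ into $Z_j+G[M]$, which has dimension $j$.

Apply Theorem 5.1, with index $jL$. Modulo some connected subgroup $H$, the sequence $\operatorname{Tr}\beta_L$ has a reduced expansion with $s$ terms, where $s+\dim H\le j$.

We have $(\pi^L-1)\operatorname{Tr}=\pi^{jL}-1$. So by Lemma 2.3, the set of terms is stable under adding $L$ to the positions. This is a free action of $\mathbb Z/j$, and therefore $j\mid s$.

Suppose $s=0$. Cancelling $\operatorname{Tr}$, we see that a fixed multiple of $\beta_L$ induces zero from $\mathcal J_U(k_L)$ to $(G/H)(k_L)$. But $\beta$ has open image in $T_\Sigma(G/H)$. Together with abundance, this shows that the image of $\beta_L$ has bounded index in $(G/H)(k_L)$. This is impossible, since $\dim H\le j<\dim G$.

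Hence $s=j$ and $H=0$, and the terms form one orbit. Cancelling $\operatorname{Tr}$ gives a one-term expansion of $\beta_L$.

If $e\mid e'$, an expansion for $e'$ induces one for $e$. By Lemma 2.3, we may normalize all the digits to be equal, and the positions are then compatible. Their residues define $t$. ∎

Put $\gamma=\alpha_*\circ\pi^{-t}:T\mathcal J_U\to T_\Sigma\mathcal J_V$.

**Proposition 4.6.** *There are $j\ge1$ with $2j\le\dim G$, and a smooth irreducible $W\subset\overline U^j\times\overline V^j$ dominating both factors, such that*
$$\gamma\circ\Bigl(\sum[x_i]\Bigr)_*=\Bigl(\sum[y_i]\Bigr)_*\ :\ \pi_1(W)\to T_\Sigma\mathcal J_V .$$

*Proof.* Fix $M_0$ with $a_0=M_0a\in\Gamma$. Let $\psi$ be general and defined over $k_e$. Choose a multiple $M$ of $M_0$, adapted to $e$, for which the congruence of Proposition 4.5 holds.

Apply Proposition 4.4 and substitute $x\mapsto\pi^{-t^{(e)}_L}x$. Identify $x\in U(k_{jL})$ with the tuple of its $j$ conjugates over $k_L$. The sum now runs over the $k_L$-points of a twist of the variety
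$$E=\{(x,y)\in U^j\times V^j\mid(Ma)(x)=M\iota(y),\ \iota(y)\in Z^\circ\}.$$
Geometrically, its coefficient sheaf is $\mathcal K=(\psi\circ\gamma)^{\boxtimes j}\boxtimes\bar\psi^{\boxtimes j}$. Neither $E$ nor $\mathcal K$ depends on $L$.

Since $E$ is non-empty for every $Z^\circ$, the closure of $(Ma)(U^j)$ is $MZ_j$. Choose $Z^\circ$ to be the inverse image of an open subset of $MZ_j$ over which $U^j$ and $V^j$ are finite and flat. Then every component of $E$ has dimension $j$ and dominates both factors.

If $\mathcal K$ were non-trivial on every component, the sum would be $O(q^{(j-1/2)L})$ by [Deligne]. So $\mathcal K$ is trivial on some component $W$.

Only finitely many $W$ can occur, up to shrinking, as $\psi$ varies. Indeed, $a_0(x)-M_0\iota(y)$ is torsion on $W$, hence equal to a constant $h$. The closure of $a_0(U^j)$ is $M_0Z_j+h$, and this leaves finitely many $h$ by (1.b). For each $h$, the variety $W$ is a dominant component of a fixed generically finite fibre product.

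For each $W$, the $\psi$ for which $\mathcal K$ is trivial on $W$ form a subgroup of $\Psi$. These finitely many subgroups contain every general $\psi$ between them. So one of them is all of $\Psi$. ∎

*End of the proof of Theorem 4.1.* Translate the image of $W$ in $\mathcal J_U\times\mathcal J_V$ so that it contains the origin, and let $A$ be the connected subgroup it generates. The group $A$ surjects onto $\mathcal J_U$. By (1.a), $T_lA$ lies in the graph of $\gamma$. Hence $A\to\mathcal J_U$ is an isogeny.

We obtain $M\ge1$ and a homomorphism $b:\mathcal J_U\to\mathcal J_V$ over $\bar k$ such that $b(\sum[x_i])-M\sum[y_i]$ is constant on $W$. Since $\pi_1(W)$ has open image in $T\mathcal J_U$, we have $b_*=M\gamma$.

Let $C$ be a component of the inverse image under $M$ of the closure of $b(U)$. The closure of its $j$-fold sum is a translate of $W_j$. By Lemma 1.1(ii), $b(U)$ is dense in $MV+c$ for some $c$.

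The map $V\to MV$ is finite, and it is generically injective by Lemma 1.1(i). So for some $s$ there is a dominant morphism $f:\overline U\to\overline V$ with $Mf+c=b\circ\pi^s$. Then $f_*=\alpha_*\circ\pi^{s-t}$.

Compose $f$ with the automorphism of $\overline U$ given by a suitable element of $G_k$, and divide by a power of the absolute Frobenius. The result is a separable morphism inducing $\alpha_*$. ∎

*Proof of Theorem C.* In case (b), take $G=J_{V_0}$. In case (a), take the torus with character group $\mathcal O(\overline{V_0})^\times/\bar k^\times$. Divisor classes of degree zero are torsion, so this torus has dimension $r_0-1$, and every cusp is a pole of a unit. In both cases the natural map $V_0\to G$ is finite and generates $G$.

Let $V'$ be a finite Galois covering of $V$ between $V_0$ and $\tilde V^{m-2}$. The corresponding subgroup of $\Pi_V^m$ surjects onto $\Pi_{V'}^2$. Also $N_{U'}/N_{V'}\le d$, and a covering of a non-hyperelliptic proper curve is not hyperelliptic. Theorem 4.1, applied to $V'\to V_0\to G$, gives a unique separable $f':\overline{U'}\to\overline{V'}$ inducing $\alpha_{V'}$.

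For $g\in\pi_1^t(U)$, the morphism $\alpha(g)f'g^{-1}$ also induces $\alpha_{V'}$. So $f'$ is $\alpha$-equivariant.

If $V''$ dominates $V'$, then $f''$ descends to a morphism $\overline{U'}\to\overline{V'}$. This morphism induces $\alpha_{V'}$ on an open subgroup. As $\Delta_{V'}^{\rm ab}$ is torsion-free, it induces $\alpha_{V'}$ everywhere, and so equals $f'$.

The limit of the $f'$, together with its quotient $U\to V$, is a realization. It is unique because each $f'$ is unique. ∎

*Proof of Theorem D.* (i) The set $\Sigma$ is infinite. If $V$ is affine, cyclic $\Sigma$-coverings unramified at one chosen cusp have arbitrarily many cusps.

If $V$ is proper, take a cyclic étale covering of large prime degree in $\Sigma$. It has large genus. It is not hyperelliptic, because the square of any automorphism of a hyperelliptic curve has a fixed point.

In both cases Theorem C applies for $m\ge3$.

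(ii) The number $N_V$ is the dimension of $H^1$ of the geometric subgroup with coefficients in a non-trivial finite-order character. Here we take coefficients in $\overline{\mathbb Q}_l$, with $l\in\Sigma$ different from both characteristics. Hence $N_U=N_V$, and Theorem C applies with $V_0=V$. By the Hurwitz formula, a separable dominant morphism between hyperbolic curves with $N_U=N_V$ is an isomorphism. ∎

To recover Theorem B, take $m=\infty$ and $d=1$. For proper $V$, use (b) and Lemma 2.1. For affine $V$, use (a) and the fact that a set large for a non-zero abelian variety is $\mathbb G_m$-large ([Saïdi-Tamagawa3], Lemma 2.7).

## §5. On morphisms with many values in a subvariety

Let $U$ be a smooth curve over $k=\mathbb F_q$ with a rational base point, and assume that $\mathcal J=\mathcal J_U$ has dimension at least $2$. Let $G$ be a split torus or an abelian variety whose connected subgroups are all defined over $k$. Put $\Gamma=\operatorname{Hom}(\mathcal J,G)$.

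**Theorem 5.1.** *Let $Z\subset G$ be a closed $k$-subvariety and $\delta>0$. Suppose that $\gamma_L\in\Gamma$ sends at least $\delta q^L$ points of $U(k_L)$ into $Z$, for almost all $L$. Then, for some connected subgroup $H$, the image of $(\gamma_L)$ in $\operatorname{Hom}(\mathcal J,G/H)$ has a reduced expansion with at most $\dim Z-\dim H$ terms.*

Neither the hypothesis nor the conclusion changes if we multiply each $\gamma_L$ by a power of $\pi$, or alter it modulo $(\pi^L-1)\Gamma$. So we may assume that
$$\gamma_L=(\pi^L-1)\xi_L,\qquad\xi_L\to\xi\in\Gamma_{\mathbb R}.\tag{5.1}$$

Define $c_L:U\to G\times U\times U$ by $c_L(x)=(\gamma_Lx,\,x,\,\pi^Lx)$. Working over $\bar k$, let $S$ be the smallest closed subset containing $c_L(U)$ for almost all $L$. It is irreducible and dominates $U\times U$. Put $z=\dim Z$.

**Lemma 5.2.** $\dim S\le z+2$.

*Proof.* Suppose that $\dim S=s+2$ with $s>z$. Let $T$ be the intersection of $S$ with $Z\times(\text{diagonal})$. Then $c_L^{-1}(T)$ has at least $\delta q^L$ points. For each $\varepsilon>0$, we shall bound this number by $C\varepsilon q^L$ for almost all $L$, with $C$ independent of $\varepsilon$. This is a contradiction.

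*Case 1: $G$ is a torus.* Let $\Lambda=\operatorname{Hom}(\mathcal J,\mathbb G_m)$ be the lattice of normalized units of $U$. Then $\xi$ maps each character $u$ of $G$ to an element $\xi(u)\in\Lambda_{\mathbb R}$.

Choose $s$ coordinates of $G$ that are algebraically independent on $S$ over $\bar k(U\times U)$. Consider the monomials $u$ of degree at most $R$ in them. By the pigeonhole principle in $\Lambda_{\mathbb R}/\Lambda$, there is a set of $\gg_\varepsilon R^s$ such monomials, with units $b_u\in\Lambda$, such that the vectors $\xi(u)-b_u$ lie within $\varepsilon$ of each other.

The restrictions of these monomials to $Z$ span a space of dimension $O(R^z)$. For large $R$ they therefore satisfy a non-trivial relation $\sum e_uu=0$ on $Z$. The function
$$F(g,x_1,x_2)=\sum e_u\,u(g)\,b_u(x_1)/b_u(x_2)$$
vanishes on $T$, but not on all of $S$. So $F\circ c_L\ne0$ for almost all $L$.

In additive notation, $F\circ c_L$ is a linear combination of the units $(q^L-1)(\xi_L(u)-b_u)$. After division by one of them, each has poles of order $O(\varepsilon q^L)$ at the cusps. Hence $F\circ c_L$ has $O(\varepsilon q^L)$ zeros on $U$.

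*Case 2: $G$ is an abelian variety.* Replace $U$ by its compactification $X$, and take closures in $G\times X\times X$. Let $\Theta$ be ample on $G$, and use the norm $\|b\|^2=\deg b^*\Theta$ on $\Gamma$.

For $b\in\Gamma$, let $\eta(b)$ be the numerical class of the pull-back of $\Theta$ under
$$(g,x_1,x_2)\mapsto g+b(x_1)-b(x_2).$$
By the theorem of the cube, $\eta(b)$ is a quadratic polynomial in $b$. It extends to $\Gamma_{\mathbb R}$ with nef values.

Put $\eta=\eta(\xi)$. It restricts to the class of $\Theta$ on each $G\times\{\text{point}\}$ and on $G\times(\text{diagonal})$. Moreover,
$$\deg c_L^*\eta=\|\gamma_L-(\pi^L-1)\xi\|^2=o(q^L).$$

Fix an ample class $h$ on $G\times X\times X$, so that $\deg c_L^*h=O(q^L)$. Put $D=R\eta+\varepsilon h$. The general fibre of $S\to X\times X$ has dimension $s$, so $\eta^sh^2\cdot S>0$. Hence
$$D^{s+2}\cdot S\gg R^s\varepsilon^2 .$$

Let $S'$ be the blow-up of $S$ along $T$, with exceptional divisor $E$. Choose $h'$ on $S'$ such that $h'$ and $h'+E$ are very ample. The class $\eta|_E$ is pulled back from $Z$, so
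$$(D+h')^{s+1}\cdot E=O(R^z).$$
Fix $R$ so large that $D^{s+2}\cdot S>(s+2)(D+h')^{s+1}\cdot E$. Replace $D$ by a nearby rational ample class which satisfies the same inequality and has $\deg c_L^*D=O(\varepsilon q^L)$.

For $0\le i<n$, the sheaf $\mathcal O_E(nD-iE)$ injects into $\mathcal O_E(nD+nh')$, because their difference is very ample. For sufficiently divisible large $n$, therefore,
$$h^0(S',nD-nE)\ge h^0(S,nD)-n\,h^0(E,nD+nh')>0 .$$
By minimality of $S$, a non-zero section does not vanish identically on the lift of $c_L$, for almost all $L$. So
$$\#c_L^{-1}(T)\le\deg c_L^*E\le\deg c_L^*D=O(\varepsilon q^L).\qquad∎$$

**Theorem 5.3** ([Moosa-Scanlon]). *Let $G'$ be a semiabelian variety over $k$, and $K$ an extension field of $k$. Let $\Gamma'\subset G'(K)$ be a finitely generated $\pi$-stable subgroup. The intersection of $\Gamma'$ with a closed subvariety of $G'_K$ is a finite union of sets*
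$$b_0+C(b_1,e_1)+\dots+C(b_r,e_r)+\Gamma_0 .$$
*Here $b_i\in\Gamma'$, $e_i\ge1$, $\Gamma_0\subset\Gamma'$ is a subgroup, and $C(b,e)=\{b+\pi^eb+\dots+\pi^{ne}b\mid n\ge0\}$.*

**Lemma 5.4.** *Assume* (5.1). *Modulo some connected subgroup $H$, the sequence $(\gamma_L)$ has an expansion in which at most $z-\dim H$ positions are not near $0$.*

*Proof.* Let $K=\bar k(U)$ and $G'=G\times\mathcal J$. Put $\Gamma'=\operatorname{Hom}(\mathcal J,G')\subset G'(K)$. Take the generic fibre of $S$ over the first copy of $U$, and close it up in $G'_K$. This gives a subvariety $S_K$ containing $(\gamma_L,\pi^L)$ for almost all $L$. By Lemma 5.2, $\dim S_K\le z+1$.

Apply Theorem 5.3, sum the geometric series, and clear denominators. We obtain $M\ge1$, elements $a_i\in\Gamma'$, and a subgroup $\Gamma_0$, such that for almost all $L$
$$M(\gamma_L,\pi^L)\in a_0+\sum_{i=1}^r\pi^{t_{i,L}}a_i+\Gamma_0 .$$
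Moreover, $MS_K$ contains all points of this form in which the exponents run through certain arithmetic progressions.

Enlarging $M$, we may assume that the Zariski closure $H_1$ of $\Gamma_0$ is connected. It is defined over $\bar k$, by rigidity of subgroups. If $a_i\ne0$, any infinite set of points $\pi^ta_i$ is dense in the curve $a_i(U)$. Thus the closure $Y$ of $\sum_{i\ge1}a_i(U)+H_1$ satisfies $a_0+Y\subset MS_K$.

Let $H\supset H_1$ be the connected stabilizer of $Y$. As $Y/H$ has finite stabilizer, each $a_i$ that is non-zero modulo $H$ raises the dimension of the sum by one. So at most $z+1-\dim H$ of $a_1,\dots,a_r$ are non-zero modulo $H$.

The projection of $Y$ to $\mathcal J$ lies in a translate of the closure of the curve $MU$. This curve has finite stabilizer, by (1.b). Hence $H\subset G$, and at most one $a_i$ with $i\ge1$ has non-zero projection to $\mathcal J$.

Compare norms in the second coordinate, after projecting $\mathcal J$ onto a non-zero torus or abelian variety. There must be exactly one such $i$, and $t_{i,L}-L$ is bounded for it. So this term, like $a_0$, has position near $0$ in $\mathbb Z/L$. At most $z-\dim H$ other terms survive modulo $H$. ∎

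*Proof of Theorem 5.1.* Suppose that $(\gamma_L)$ has expansions modulo $H'$ and modulo $H''$. Then it has one modulo $(H'\cap H'')^0$, because $G/(H'\cap H'')^0\to G/H'\times G/H''$ has a left inverse up to isogeny. So there is a smallest connected subgroup $H_0$ modulo which an expansion exists.

Multiply each $\gamma_L$ by a power of $\pi$, so that no position of this expansion is near $0$. Then arrange (5.1), and apply Lemma 5.4.

The resulting subgroup $H$ contains $H_0$. By Lemma 2.3, the reduced expansion modulo $H$ has no position near $0$. It therefore has at most $z-\dim H$ terms. ∎
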